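\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\C P}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\hW}{\widehat W}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\id}{id}
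\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Fillings of the sphere relative to the boundary]{On symplectic fillings of the standard contact sphere relative to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symplectically aspherical filling of the standard contact sphere $(S^{2n-1},\xi_{\st})$, $n\ge 3$, closes up to a homotopy $2n$-sphere. We show that this homotopy sphere has odd order. Thus the Eliashberg--Floer--McDuff theorem holds relative to the boundary at the prime $2$. For odd $n$, every real aspherical filling is diffeomorphic to the ball relative to the boundary. We also obtain restrictions on the smooth isotopy classes of contactomorphisms of $S^{2n-1}$ and of compactly supported symplectomorphisms of $\R^{2n}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

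By a \emph{filling} of the standard contact sphere $(S^{2n-1},\xi_{\st})$ we mean a connected strong symplectic filling $(W,\omega)$ together with an identification $\p W=S^{2n-1}$ of cooriented contact manifolds. It is \emph{aspherical} if $\omega$ vanishes on $\pi_2(W)$, as is the case for Liouville fillings.

Gromov \cite{Gro} proved that the aspherical filling is unique when $n=2$. For $n\ge3$, the theorem of Eliashberg--Floer--McDuff \cite{McD} says that $W$ is diffeomorphic to the ball $B^{2n}$. This has been extended to many other contact manifolds, for instance in \cite{BGZ,Zh1,Zh2}. Lagrangian versions were proved by Kim--Kwon \cite{KK} and Shamim Shahul \cite{Sha}.

The diffeomorphism $W\cong B^{2n}$ comes from the $h$-cobordism theorem, which gives no control on the boundary. The missing information is the class of the homotopy sphere
$$
\Sigma_W:=W\cup_{S^{2n-1}}(-B^{2n})
$$
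in the finite abelian group $\Theta_{2n}$ of Kervaire--Milnor \cite{KM}. It vanishes if and only if the identity of $S^{2n-1}$ extends to a diffeomorphism $W\to B^{2n}$. Uniqueness relative to the boundary is one of the questions on fillings listed by Zhou \cite{Zh1}. The corresponding question for Lagrangian disks has been studied since the work of Abouzaid \cite{Abo}, see \cite{EKS,AACK}. To our knowledge, no restriction on $\Sigma_W$ was known in any dimension. Our main result determines its $2$-primary part in all dimensions.

\begin{TheoremA}\label{thm: A}
Let $W$ be an aspherical filling of $(S^{2n-1},\xi_{\st})$ with $n\ge3$. Then $\Sigma_W$ has odd order in $\Theta_{2n}$.
\end{TheoremA}

The group $\Theta_{2n}$ has even order for infinitely many $n$, for example when $n\equiv1 \pmod 4$. It is a non-trivial $2$-group for $2n=8,14,16,18,22,24,28,32,34$; see \cite{KM} and the tables in \cite{Rav}. In these dimensions every aspherical filling is therefore diffeomorphic to the ball relative to the boundary.

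Recall that $\pi_0\mathrm{Diff}^+(S^{2n-1})\cong\Theta_{2n}$ by Cerf \cite{Cerf}. The contact structures $\varphi^*\xi_{\st}$ for exotic diffeomorphisms $\varphi$ are considered in \cite[Section 5]{Zh2}, where the problem of comparing them with $\xi_{\st}$ is pointed out.

\begin{corollary}\label{cor: cont}
Let $n\ge3$. Every coorientation-preserving contactomorphism of $(S^{2n-1},\xi_{\st})$ has odd order in $\pi_0\mathrm{Diff}^+(S^{2n-1})$. As $\varphi$ runs through the Sylow $2$-subgroup, the cooriented contact structures $\varphi^*\xi_{\st}$ are contactomorphic and homotopic as almost contact structures, but pairwise non-isotopic.
\end{corollary}

We call a filling \emph{real} if it carries an anti-symplectic involution that restricts to complex conjugation on $S^{2n-1}$. Kim--Kwon \cite{KK} showed that in a real Liouville filling the fixed Lagrangian is a ball for $n\ge6$. For the ambient filling we get a complete answer in half of the dimensions.

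\begin{TheoremA}\label{thm: B}
If $n\ge3$ is odd, then every real aspherical filling of $(S^{2n-1},\xi_{\st})$ is diffeomorphic to $B^{2n}$ relative to the boundary.
\end{TheoremA}

A compactly supported diffeomorphism $\phi$ of $\R^{2n}$ determines a class $\Sigma_\phi\in\Theta_{2n+1}$. Casals--Keating--Smith \cite{CKS} realized exotic classes by symplectomorphisms of a non-standard form, and raised the question for the standard form; see also \cite{HT} for tori. A one-parameter version of our argument gives the following restriction.

\begin{TheoremA}\label{thm: C}
If $\phi$ is a compactly supported symplectomorphism of the standard $\R^{2n}$ with $n\ge3$, then $\Sigma_\phi$ has odd order in $\Theta_{2n+1}/bP_{2n+2}$.
\end{TheoremA}

As in \cite{Abo}, we read off the smooth structure from the framed bordism class of a moduli space. The filling defines a class $\nu$ in the stable stem $\pi_{2n}^s$. We view $W$ as the moduli space of constant holomorphic spheres, and we keep track of the action of the Klein four-group $\Gamma$ on the domain $\CP^1$. Attaching four lines and smoothing the nodes produces spheres that meet $W$ only over small disks. No point of $\CP^1$ is fixed by $\Gamma$, so each of these disks has a proper stabilizer. It follows that $\nu$ is annihilated by the element
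\begin{equation}\label{eq: z}
z=2+[\Gamma]-[\Gamma/H_1]-[\Gamma/H_2]-[\Gamma/H_3]
\end{equation}
of the Burnside ring, where $H_1,H_2,H_3$ are the subgroups of order two. Here $z$ acts through the \emph{multiplicative} infinite loop structure of the units of the sphere spectrum.

The second half of the proof is homotopy theory. We show that, at the prime $2$, a class which is annihilated by $z$ and has trivial $\alpha$-invariant lies in the image of $J$. The element $z$ is the one behind Borel's formula in Smith theory \cite[Section III.5]{tD}. Our use of operations on finite sets is in the spirit of Segal's proof of the Kahn--Priddy theorem \cite{Seg}.

\begin{remark}
We do not prove that $\Sigma_W$ always vanishes. For an odd prime $p$, the group $\Z/p\times\Z/p$ acts effectively only on curves of positive genus, and there the constant maps are obstructed. The first case left open is that of the elements of order $3$ in $\Theta_{10}$. We also make no claim about the symplectomorphism type of $W$.
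\end{remark}

\subsection*{Organization of the paper}
Section~\ref{sec: curves} contains the analysis, whose outcome is Proposition~\ref{prop: local}. Section~\ref{sec: relations} derives two relations on $\nu$ from it. Section~\ref{sec: detection} shows that these relations force $\nu$ into the image of $J$, and does not depend on the analysis. The results above are proved in Section~\ref{sec: proofs}.

\section{Holomorphic spheres with Klein symmetry}\label{sec: curves}

\subsection{Stable degree}\label{sec: degree}
We recall the degree of a framed Fredholm map, which goes back to Elworthy--Tromba \cite{ET}; compare \cite{BF}. Let $QS^0$ be the space of stable self-maps of the sphere, and let $SG\subset QS^0$ be the component of the identity. Smash product makes $SG$ an infinite loop space \cite{May}, which we write multiplicatively. We identify $\pi_d(SG)$ with $\pi_d^s$ for $d>0$.

A \emph{Fredholm problem} over a compact manifold with corners $X$ is a smooth family, parametrized by $X$, of
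\begin{itemize}
\item maps $F\colon\cB\to\cE$ from a Banach manifold to a Banach space, and
\item isomorphisms $L_u\colon T_u\cB\to\cE$ such that $d_uF-L_u$ is compact,
\end{itemize}
whose total zero set is compact.

Choose a vector bundle $\cO\to X$ and a linear map $\iota\colon\cO\to\cE$ such that $(1-s)dF+sL-\iota$ is onto at every zero and for all $s\in[0,1]$. Near the zero set, $\cT=\{(u,o)\mid F(u)=\iota(o)\}$ is a finite-dimensional manifold submersing to $X$. The homotopy in $s$ identifies its vertical tangent bundle with $\ker(L-\iota)\cong\cO$. A fiberwise embedding of $\cT$ in a vector bundle $V$ thus gives a fiberwise open embedding of $\cT\times_XV$ in $\cO\oplus V$. Collapsing onto a neighborhood of the zero set and applying $(u,o,v)\mapsto(o,v)$, we get a fiberwise self-map of the sphere bundle $S^{\cO\oplus V}$. This is the \emph{degree} $X\to QS^0$. The following properties are immediate from the construction.

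\begin{itemize}
\item[(D1)] Choices made near a closed subset of $X$ extend over $X$ after stabilization.
\item[(D2)] If there is exactly one zero over each point of $X$ and $dF=L$ there, we may take $\cO=V=0$. The degree is then $1$.
\item[(D3)] A product of choices is a choice for a product of problems, and it gives the smash product of the degrees. This includes products over the fibers of a finite covering.
\item[(D4)] Suppose $F=(F_1,F_2)$ and $L=(L_1,L_2)$, with $dF_2=L_2$ along $F_2^{-1}(0)$. The restriction of $(F_1,L_1)$ to $F_2^{-1}(0)$ is again a problem, called a \emph{reduction}. Choices for the reduction are choices for $F$, with the same framed manifold $\cT$ and the same degree.
\end{itemize}

Shrinking $\cB$ to a neighborhood of the zeros also counts as a reduction. By (D1) and (D4), the degree is defined for families that are pieced together by reductions. In our applications $\iota$ takes values in smooth forms supported in the interior of the domain. Then $\cT$ consists of smooth maps, so it does not depend on how a family of domains is trivialized.

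\subsection{The class of the filling}\label{sec: class}
Let $W$ be as in Theorem~\ref{thm: A}. After attaching a collar and rescaling, we form
$$
\hW=W\cup_{S^{2n-1}}(\C^n\setminus \operatorname{Int}B^{2n}).
$$
By \cite{McD} this manifold is contractible, so its symplectic form is exact. We fix a compatible almost complex structure $J$, a smooth map $\pi\colon\hW\to\C^n$ with $\pi(W)\subset B^{2n}$, and a complex trivialization $\Phi\colon(T\hW,J)\to\C^n$. We take all three to be standard on a neighborhood of $\C^n\setminus\operatorname{Int}B^{2n}$. Such a $\Phi$ exists, because the obstruction in $\pi_{2n-1}U(n)=\Z$ is detected by the relative Euler number $\chi(W)-\chi(B^{2n})=0$.

From now on $X=D^2\times D^{2n-2}\subset\C\times\C^{n-1}$, with points $x=(x_1,x')$, and $R$ is a large constant. Consider the problem
\begin{equation}\label{eq: nu}
\cB=\hW,\qquad F(y)=\pi(y)+Rx,\qquad L=\Phi .
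\end{equation}
It satisfies (D2) over $\p X$, so its degree is a class $\nu\in\pi_{2n}(SG)$. By the Pontryagin--Thom construction, $\nu$ is represented by $\pm\Sigma_W$ with some stable framing.

We will need the following estimate. It involves only function theory.

\begin{lemma}\label{lem: estimate}
There are constants $\epsilon>0$ and $A>1$, depending only on $n$, with the following property. Let $S$ be a compact connected Riemann surface. Let $f=(f_1,\dots,f_n)$, where $f_1$ is a non-constant meromorphic function on $S$ with at most four zeros, counted with multiplicity, and $f_2,\dots,f_n$ are constant. Let $g\colon S\to\C^n$ be continuous, and holomorphic wherever $|f+g|>1$. Put $M=\max|g|$.
\begin{enumerate}
\item If $S$ is closed, then $g(S)$ has diameter at most $A$.
\item Suppose that $f_1$ has no poles and that, for some $\rho\ge\max(2M,A)$, we have $|f_1|\ge2\rho$ on $\p S$ and $|g|\le\epsilon M$ wherever $|f_1|\ge\rho/2$. Then $M\le A$.
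\end{enumerate}
\end{lemma}

\begin{proof}
Let $r\ge2$ be a number to be fixed below, put $\epsilon=1/r$, and require $A\ge r$. The implied constants depend only on $n$. In case (1), move a constant from $g$ to $f$ so that $g$ vanishes somewhere. In both cases we then have $\min|g|\le M/2$, and it suffices to bound $M$. We may assume $M>0$.

Put $v=f_1+g_1$. This is a holomorphic branched covering of degree $k\le4$ over $\{|y|>1\}\cup\{\infty\}$ in case (1), and over $\{1<|y|<3\rho/2\}$ in case (2). One sees this by counting poles in the first case and from the winding number along $\p S$ in the second. Fix $j$ and set
$$
p_y(T)=\prod_{v(\zeta)=y}\big(T-g_j(\zeta)/M\big).
$$
The coefficients of $p_y$ are holomorphic in $y$ and bounded by $6$.

In case (1), the Schwarz lemma gives $p_y=p_\infty+O(1/r)$ for $|y|\ge r$. In case (2), the negative part of the Laurent series of each coefficient is $O(1/r)$ for $|y|\ge r$. The lower coefficients are $O(1/r)$ on $|y|=\rho$ by hypothesis. The maximum principle, applied to the non-negative parts, gives $p_y=T^k+O(1/r)$ for $r\le|y|\le\rho$. Put $\ell=r+Mr^{-1/4}$. In both cases, $g_j$ maps $\{|v|\ge r\}$ into a union of at most four closed disks of radius $O(\ell)$.

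Enlarge these radii by $r$. If $j\ge2$, add the closed unit disk centered at $-f_j$. Call the union $\Delta$. On $S_0=\{|v|\le r\}$ let $h=g_j$ if $j\ge2$, and let $h=-f_1=g_1-v$ if $j=1$. Then $h$ is bounded, is holomorphic over $\C\setminus\Delta$, and maps the frontier of $S_0$ into $\Delta$. By the open mapping theorem, $h$ misses the unbounded component of $\C\setminus\Delta$.

Hence all of $g_j(S)$ lies within distance $O(\ell)$ of five points. Being connected, it has diameter $O(\ell)$. So $M=O(r+Mr^{-1/4})$, which bounds $M$ once $r$ is large enough.
\end{proof}

\subsection{A family of spheres}\label{sec: family}
Let $\Gamma=\{\zeta\mapsto\pm\zeta^{\pm1}\}$ act on $\CP^1$. The quotient map $q(\zeta)=\zeta^2/(\zeta^4+1)$ has four simple poles. Its critical values are $c_1,c_2,c_3=0,\frac12,-\frac12$, and the two points over $c_i$ have stabilizer $H_i$. For $t\in[0,1]$ let
$$
C_t=\{(\zeta,w)\mid(\zeta^4+1)w=t\zeta^2\}\subset\CP^1\times\CP^1 .
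$$
For $t>0$ this is the graph of $tq$. The nodal curve $C_0$ consists of the \emph{main component} $\{w=0\}$ and four \emph{lines}, which $\Gamma$ permutes freely. Let $\mu_t$ be the invariant probability measure on $C_t$ with total mass $t$ on the four points where $w=\infty$, and total mass $1-t$ on the two points where $\zeta\in\{0,\infty\}$.

For a map $u$ from a part of $C_t$ to $\hW$ and for $x\in X$, we always write
$$
f=R(we_1-x),\qquad g=\pi\circ u-f ,
$$
where $e_1=(1,0,\dots,0)$. Fix $p>2$. Let $\cB$ be the space of continuous maps $u\colon C_t\setminus\{w=\infty\}\to\hW$ which are $W^{1,p}_{\mathrm{loc}}$ on each component and for which $g$ extends to a $W^{1,p}$ map. Writing tangent vectors as $\gamma=\Phi(\dot u)$, we define the problem $\cP_t$ by
$$
F(u)=\Big((u^*\Phi)^{0,1},\int g\,d\mu_t\Big),\qquad L\gamma=\Big(\db\gamma,\int\gamma\,d\mu_t\Big).
$$
The operator $L$ is invertible since $C_t$ has arithmetic genus zero. The difference $dF-L$ has order zero and is compact.

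Every zero of $F$ satisfies
\begin{equation}\label{eq: bound}
|g|\le A .
\end{equation}
For $t>0$ this is Lemma~\ref{lem: estimate}(1). For $t=0$, the map $u$ is constant on the main component by exactness. Hence $g=0$ there, and we apply the lemma on each line.

By \eqref{eq: bound}, $g$ is holomorphic and bounded on a fixed neighborhood of $\{w=\infty\}$. Stokes' theorem then bounds the energy outside a smaller neighborhood. There are no bubbles, again by exactness. By Gromov compactness \cite{MS}, $\cP_0$ is a Fredholm problem over $X$, and the $\cP_t$ form a Fredholm problem over $X\times[t_0,1]$ for each $t_0>0$.

\subsection{Local problems}\label{sec: localproblems}
Put $\delta=1/20$. We use two kinds of subsurfaces $D\subset C_t$.
\begin{itemize}
\item The four \emph{small disks} $\{|w-x_1|\le\delta/2\}$. We use them when $|x_1|=1$, and when $t=1$ and $|x_1-c_i|\ge\delta$ for all $i$.
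\item The two \emph{large disks} $\{|w-c_i|\le4\delta\}$. We use them when $t=1$ and $|x_1-c_i|\le3\delta$.
\end{itemize}
In each case $D$ misses the support of $\mu_t$.

A \emph{Green operator} on $D$ is a right inverse $Q\colon L^p\to W^{1,p}$ of $\db$ with two properties. Its kernel differs from the Cauchy kernel by a smooth one, and $Q\db\gamma=\gamma$ whenever $\gamma|_{\p D}=0$. Green operators form a convex set. Each of them defines a \emph{local problem}
$$
\cB=\{u\in W^{1,p}(D,\hW)\mid |g|<2A,\ g\in\im Q\},\qquad F(u)=(u^*\Phi)^{0,1},\qquad L=\db .
$$
The condition $g\in\im Q$ involves only the boundary values of $u$, and these lie outside $W$. Hence $\Phi$ identifies $T_u\cB$ with $\im Q$, and $L$ is invertible.

We obtain Green operators in the following ways.
\begin{itemize}
\item Extending a form by zero and applying the operator $L^{-1}$ of $\cP_t$ gives the \emph{induced} operator on $D$. It is smooth in $t\in[0,1]$; near $t=0$ this follows from \eqref{eq: neck} below.
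\item In the same way, an operator on the large disks induces one on the small disks inside them.
\item Write $Q$ as a block matrix indexed by the components of $D$. Multiplying the off-diagonal blocks by a number in $[0,1]$ gives another Green operator. We call this \emph{damping}.
\end{itemize}
We use only a compact family of Green operators, which does not depend on $R$.

\begin{lemma}\label{lem: localbound}
For $R$ large, every zero of these local problems satisfies $|g|\le A$. In particular, their zero sets are compact.
\end{lemma}

\begin{proof}
Let $M=\max|g|\le2A$. Let $\beta$ be a fixed function of $f_1$ that equals $0$ where $|f_1|\le3A$ and $1$ where $|f_1|\ge4A$. Since $g$ is holomorphic where $|f_1|\ge3A$, we have
\begin{equation}\label{eq: cutoff}
\beta g=Q(g\,\db\beta).
\end{equation}
The form $\db\beta$ has bounded $L^2$-norm, and its support has area $O(1/R)$. Its $L^1$-norm is therefore $O(R^{-1/2})$. Hence $|g|=O(MR^{-1/2})$ wherever $|w-x_1|\ge\delta/8$. Now apply Lemma~\ref{lem: estimate}(2), with $\rho=\delta R/4$, on a component where $|g|$ attains $M$. Compactness follows from Gromov compactness in the interior and from \eqref{eq: cutoff} near $\p D$.
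\end{proof}

Fix such an $R$. If $|g|<2A$, then $u$ maps the complement of $D$ into the standard region, where the equation is linear. Imposing this part of the equation and the condition $\int g\,d\mu_t=0$ is a reduction of $\cP_t$. The result is the local problem of the induced Green operator. It has no extra zeros, since the holomorphic extension of $g$ over $C_t\setminus D$ obeys the maximum principle.

A local problem on the large disks reduces to the small disks in the same way. Here the extension of $g$ is small by \eqref{eq: cutoff}. Finally, if $|x'|=1$, then every zero avoids $W$ and satisfies $g=0$. Thus $\cP_t$ has the following property.
\begin{itemize}
\item[$(*_t)$] For $|x'|=1$ the problem satisfies (D2). For $|x_1|=1$ it reduces to the local problem on the small disks, with the Green operator induced from $C_t$.
\end{itemize}

\subsection{Degeneration}\label{sec: degeneration}
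We now compare smooth and nodal domains. We make the equation linear on the necks, so that no gluing theorem is needed.

\begin{lemma}\label{lem: neck}
For small $t_0>0$ there is a $\Gamma$-equivariant path of Fredholm problems over $X$ from $\cP_{t_0}$ to $\cP_0$. Along the path $t$ decreases weakly from $t_0$ to $0$, and $(*_t)$ holds throughout.
\end{lemma}

\begin{proof}
Near each node of $C_0$ the function $b=1/q(\zeta)$ is a coordinate on the first factor, and $C_t=\{bw=t\}$. Let $N_j(r)=\{|b|,|w|\le r\}$, $j=1,\dots,4$, be the necks. Fix an invariant cut-off function $\beta$ on $\CP^1\times\CP^1$ that equals $1$ on each $N_j(1/4)$ and is supported in the union of the $N_j(1/2)$.

Choose a $\C^n$-valued map $\psi(y,u)$, defined near the diagonal of $\hW\times\hW$, such that $\psi(y,y)=0$ and $d_u\psi=\Phi$ along the diagonal. We take $\psi(y,u)=u-y$ whenever $u\notin W$. Let $\chi(y,u)$ be a cut-off function that equals $1$ where $|\psi|\le\kappa$ and $0$ where $|\psi|\ge2\kappa$. For $s\in[0,1]$ define a domain-dependent one-form on $\hW\times\hW$ by
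$$
\Phi^s=\Phi_u+s\beta\chi\,(d\psi+\Phi_y-\Phi_u),
$$
where $\Phi_y$ and $\Phi_u$ are the pullbacks of $\Phi$ from the two factors.

Take $\kappa$ small. For fixed $y$, the form $\Phi^s$ is then a coframe on $\hW$ close to $\Phi$. It defines a tame almost complex structure which is standard outside $W$. Given points $y_1,\dots,y_4$, we modify $F$ by using $\Phi^s$, with $y=y_j$, near the $j$-th node. The proofs of \eqref{eq: bound} and of the energy bound are unchanged.

As $t\to0$, solutions with bounded $y_j$ subconverge in the sense of Gromov to solutions on $C_0$, with no further bubbles. So we can fix $r<1/4$, and then $t_0<r^2/2$, such that for $t\le t_0$ all the sets $u(N_j(r))$ have diameter much smaller than $\kappa$.

Choose a $\Gamma$-orbit of points $p_j$ on the circles $\{|b|=r\}$, and from now on set $y_j=u(p_j)$. Write tangent vectors as $\gamma=\Phi^s(\dot y_j,\dot u)$. This is a trivialization of $T\cB$, because $\gamma(p_j)=\Phi(\dot y_j)$. Keeping the formula for $L$, we obtain Fredholm problems $\cP_t^s$ with $\cP_t^0=\cP_t$. It remains to connect $\cP^1_{t_0}$ to $\cP^1_0$.

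Let $s=1$, and consider maps with $|\psi(y_j,u)|<\kappa$ on $N_j(r)$. The equation on the neck says that $\psi(y_j,u)$ is holomorphic, and its linearization is exactly $\db\gamma$. We reduce by these four equations. What remains is a problem on the complement of the necks, a surface that does not depend on $t$, with a boundary condition.

To describe this condition, write the boundary values of $\psi(y_j,u)$ as $\sum a_k(b/r)^k$ on $\{|b|=r\}$ and as $\sum a'_k(w/r)^k$ on $\{|w|=r\}$. They extend holomorphically over the neck if and only if
\begin{equation}\label{eq: neck}
a_0=a_0',\qquad a_{-k}=(t/r^2)^ka'_k,\qquad a'_{-k}=(t/r^2)^ka_k\qquad(k\ge1).
\end{equation}
The extension satisfies $|\psi|<\kappa$ by the maximum principle. The equations \eqref{eq: neck} are given by a split surjective operator that is smooth in $t\in[0,t_0]$ and annihilates constants. They therefore cut out a smooth family of Banach manifolds, whose tangent vectors are the $\gamma$ that extend holomorphically over the necks. By the choice of $r$ and $t_0$, the total zero set is compact. This gives the required path.

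If $x\in\p X$ and $|g|<2A$, then $u$ maps the support of $\beta$ outside $W$. There $\Phi^s$ is standard, so $(*_t)$ holds throughout.
\end{proof}

For $y\in\hW$, the \emph{line problem at $y$} has as its domain the maps $u\colon\C\to\hW$ with $u(0)=y$ and $\pi\circ u-Rwe_1\in W^{1,p}(\CP^1)$. It has $F(u)=(u^*\Phi)^{0,1}$ and $L=\db$. Its zeros form a compact set as $y$ ranges over a compact set, by Lemma~\ref{lem: estimate}(1) and Gromov compactness.

\begin{lemma}\label{lem: bottom}
There is a $\Gamma$-equivariant path of problems satisfying $(*_0)$ from $\cP_0$ to the product of \eqref{eq: nu} with four copies of the line problem at a point $h(x)\in\hW$. The group $\Gamma$ acts trivially on the first factor and permutes the other four freely.
\end{lemma}

\begin{proof}
On the main component the solutions are the constant maps, and the linearization at a constant map is $\db$. We reduce by this equation. The unknowns are then a point $y\in\hW$ and four maps $u_j$ on the lines, with $u_j(0)=y$. The equations are $\pi(y)+Rx=0$ and $(u_j^*\Phi)^{0,1}=0$.

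Since $\hW$ is contractible, there is a smooth homotopy $h_s\colon\hW\times X\to\hW$ from $h_0(y,x)=y$ to a map $h(x)$ of $x$ alone. We can arrange that $h_s(-Rx,x)=-Rx$ for $x\in\p X$. Replace the matching condition by $u_j(0)=h_s(y,x)$, and keep $L=(\Phi(\dot y),\db\gamma_1,\dots,\db\gamma_4)$.
\end{proof}

\subsection{Localization}\label{sec: localization}
Let $d=2n$ and $Y=\Omega^{d-2}SG$. By (D2), a problem that depends on $x'\in D^{2n-2}$ as above has its degree in $Y$.

Let $\bS=\p(D^2\times[0,1])$. We regard $\nu$ as a map $\bS\to Y$ that equals $1$ outside the bottom face. Let $\Delta_i$ be the disk of radius $2\delta$ about $c_i$ in the top face, and let $P\subset\bS$ be the complement of the interiors of the $\Delta_i$.

The $\Gamma$-covering $q^{-1}(D^2)\to D^2$ of the top face is trivial over its boundary. Extend it trivially over the side and the bottom to a branched covering $\widetilde\bS\to\bS$. Then $\widetilde\bS\cong\CP^1$ as a $\Gamma$-space. Let $\widetilde P$ be the preimage of $P$, and let $\widetilde\Delta_i$ be one of the two disks over $\Delta_i$.

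\begin{proposition}\label{prop: local}
Let $Z$ be a closed connected manifold with a free $\Gamma$-action. There are maps $m\colon P\to Y$ and $m_i\colon Z/H_i\times\Delta_i\to Y$ with the following properties.
\begin{enumerate}
\item The map $m$ is homotopic to a constant map.
\item Over $\p\Delta_i$, the map $m_i$ is the product of $m$ over the fibers of the double covering $(Z\times\p\widetilde\Delta_i)/H_i\to Z/H_i\times\p\Delta_i$.
\item Define $U\colon Z/\Gamma\times\bS\to Y$ over $P$ as the product of $m$ over the fibers of $(Z\times\widetilde P)/\Gamma\to Z/\Gamma\times P$, and over $\Delta_i$ as the product of $m_i$ over the fibers of $Z/H_i\to Z/\Gamma$. Then $U\cdot\nu$ extends over $Z/\Gamma\times D^2\times[0,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Concatenate the problems $\cP_t$, $t\ge t_0$, with the paths of Lemmas~\ref{lem: neck} and~\ref{lem: bottom}. This gives an equivariant family over $X\times[0,1]$, with $\cP_1$ on the top and the product problem on the bottom. Over the top and the side it reduces to local problems. We attach a collar along these two faces and use it to deform the Green operators in two steps.

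First damp the operator on the large disks. We do this completely for $|x_1-c_i|\le2\delta$, and not at all near $|x_1-c_i|=3\delta$. The problem over $\Delta_i$ is now a product of two factors, one for each large disk.

Next reduce to the small disks wherever they are in use, and damp the resulting operator. We do this completely over $P$, and not at all near $|x_1-c_i|=\delta$. The product decomposition over $\Delta_i$ is preserved. Along the edge of the bottom face the operator is already block diagonal, so nothing changes there.

Now twist the equivariant family with $Z$, to get a family over $Z/\Gamma$. Over $P$ it is a product of four factors, indexed by the points of a fiber of $\widetilde P$. By equivariance, each factor depends only on the point of $P$ and on $x'$. Over $\Delta_i$ it is a product of two factors indexed by $\Gamma/H_i$, and along $\p\Delta_i$ each of these is a product of two of the previous factors. On the bottom there is also the factor \eqref{eq: nu}.

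We make the choices of Section~\ref{sec: degree} in the following order. First choose them for a single factor over $P$, which defines $m$. Then extend the product choices from $\p\Delta_i$ over $\Delta_i$, which defines $m_i$. Finally extend the product choices from $\bS$ over the interior. Properties (2) and (3) follow from (D1) and (D3).

For (1), note that $P$ deformation retracts onto its part in the top face. There, in the coordinate $w-x_1$, the problem on one small disk depends on $x_1$ only through its Green operator. Deform this operator linearly to the Cauchy transform.
\end{proof}

\section{The smooth structure of the filling}\label{sec: smooth}

\subsection{Two relations}\label{sec: relations}
The element $z$ in \eqref{eq: z} defines a map $B\Gamma\to QS^0$. Since $QS^0$ acts on every infinite loop space by infinite loop maps, we get a map
$$
z\colon SG\longrightarrow\Map(B\Gamma,SG).
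$$
Under this action a finite $\Gamma$-set $T$ sends $a$ to the product $a^T=\prod_Ta$.

\begin{lemma}\label{lem: zrel}
The class $z\nu\in\pi_d\Map(B\Gamma,SG)$ is trivial.
\end{lemma}

\begin{proof}
We have $\widetilde\bS=S(V)$, where $V$ is the sum of the three non-trivial real characters of $\Gamma$. The number of fixed points of $z$ is $0$ for every proper subgroup and $2$ for $\Gamma$. Hence $z=1+\deg(-\id_V)$, where $\deg$ is the equivariant degree.

Over $S(V)$, the bundle $V$ splits as a trivial line plus an oriented plane bundle. Rotating the plane deforms $-\id_V$ to the reflection in the trivial line, whose degree is the constant $-1$. So the pullback of $z$ to $(Z\times\widetilde\bS)/\Gamma$ has a null-homotopy $\tau$. Collapsing each of the six disks over the $\Delta_i$ to a point is an equivariant homotopy equivalence. We may therefore assume that over $\Delta_i$ the null-homotopy $\tau$ is pulled back from $Z/H_i$.

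Letting $\tau$ act gives null-homotopies of $zm$ over $(Z\times\widetilde P)/\Gamma$ and of $zm_i$ over $Z/H_i\times\Delta_i$. The action of $\tau$ is a homotopy through infinite loop maps, so it commutes coherently with products over finite coverings. Hence these null-homotopies are compatible with Proposition~\ref{prop: local}(2), and their products form a null-homotopy of $zU$.

By Proposition~\ref{prop: local}(3), $z\nu$ extends over $Z/\Gamma\times D^2\times[0,1]$. It is thus trivial in $\pi_d\Map(Z/\Gamma,SG)$. Now let $Z$ approximate $E\Gamma$. The groups involved are finite, so there is no $\lim^1$ term.
\end{proof}

The unit of real $K$-theory gives an infinite loop map $\alpha\colon SG\to BO_\otimes$ \cite{May}. On homotopy groups it is the $\alpha$-invariant $\pi_d^s\to\pi_dKO$.

\begin{lemma}\label{lem: alpha}
We have $\alpha(\nu)=0$.
\end{lemma}

\begin{proof}
Since $\nu$ has finite order, we may assume that $d\equiv1,2\pmod8$. Then $\pi_dKO=\Z/2$, and $\pi_{d-2}KO$ is torsion-free. As $\pi_0Y$ is finite, Proposition~\ref{prop: local}(1) shows that $\alpha\circ m$ is homotopic to the constant map $1$.

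Such a homotopy turns each $\alpha\circ m_i$ into a map that equals $1$ over $\p\Delta_i$. Since $Z/H_i$ is connected, this map determines a single class $a_i\in\pi_dKO$. Restricting Proposition~\ref{prop: local}(3) to a point of $Z/\Gamma$ gives $\alpha(\nu)+2(a_1+a_2+a_3)=0$.
\end{proof}

\subsection{Detecting the cokernel of $J$}\label{sec: detection}
In this section all infinite loop spaces are completed at $2$, and $\Z_2$ denotes the $2$-adic integers. We write $G/O=SG/SO$.

\begin{theorem}\label{thm: detection}
Let $d\ge3$ and $\nu\in\pi_d(SG)$. If $z\nu$ is trivial and $\alpha(\nu)=0$, then $\nu$ maps to zero in $\pi_d(G/O)$.
\end{theorem}

We will build a self-equivalence of $G/O$ out of $z$ and $\alpha$. We use the following known results, in which $E$ is an elementary abelian $2$-group.

\begin{itemize}
\item[(H1)] The map $J\colon SO\to SG$ is an infinite loop map. The Barratt--Priddy--Quillen map from finite sets to $QS^0$ takes cartesian products to smash products, coherently \cite{May}.
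\item[(H2)] (Segal conjecture \cite{AGM}.) The space $\Map(BE,QS^0)$ is the completed $K$-theory space of finite $E$-sets. In particular $[BE,QS^0]=A(E)\otimes\Z_2$, where $A(E)$ is the Burnside ring.
\item[(H3)] (Atiyah--Segal \cite{AS}.) The group $[BE,BO]$ is the free $\Z_2$-module on the classes $\sigma-1$, where $\sigma$ runs through the non-trivial real characters. The group $[BE,SO]$ has exponent $2$.
\item[(H4)] (Quillen \cite{Qui}; see \cite[Chapter 3]{MM}.) The mod $2$ cohomology of the symmetric groups, and hence that of $SG\simeq Q_0S^0$, is detected by maps from the spaces $BE$.
\item[(H5)] (Sullivan; see \cite[Chapter 5]{MM}.) There is an $H$-map $e\colon G/O\to BSO_\otimes$ that induces $\alpha$ on $\pi_d(SG)$ for $d\ge3$. There is a map $s\colon BSO\to G/O$ with $e\circ s\simeq\id$.
\end{itemize}

For $a\in A(E)\otimes\Z_2$ and a subgroup $K\le E$, let $a_K\in\Z_2$ be the number of $K$-fixed points, called the \emph{mark} at $K$. The marks determine $a$. The group $[BE,SG]$ consists of the elements whose mark at the trivial subgroup is $1$, and all their marks are odd.

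Suppose that $K/K_0\cong\Z/2\times\Z/2$, and let $K_1,K_2,K_3$ be the intermediate subgroups. Burnside's lemma gives $a_{K_0}+a_{K_1}+a_{K_2}+a_{K_3}\equiv0\pmod4$. For $a\in[BE,SG]$ it follows that
\begin{equation}\label{eq: congruence}
b_{K,K_0}(a):=\frac{a_{K_0}}{a_{K_1}a_{K_2}a_{K_3}}\equiv1\pmod4 .
\end{equation}

\begin{lemma}\label{lem: GO}
The map $[BE,SG]\to[BE,G/O]$ is onto. The squared marks $(a_K^2)_{K\le E}$ identify $[BE,G/O]$ with a compact subgroup of $\prod_K(1+8\Z_2)$.
\end{lemma}

\begin{proof}
The total Stiefel--Whitney class of $\sum n_\sigma(\sigma-1)$ is $\prod(1+w_1(\sigma))^{n_\sigma}$. It equals $1$ only if all $n_\sigma$ vanish, as one sees by extracting square roots and taking the logarithmic derivative. Stiefel--Whitney classes are defined for spherical fibrations. Hence $[BE,BSO]\to[BE,BSG]$ is injective, and the first claim follows.

By (H3), the image of $[BE,SO]$ consists of elements whose marks are all $\pm1$. Conversely, let $a$ be such an element. By \eqref{eq: congruence}, it is determined by its marks at the subgroups of index at most $2$. Choose a representation $V$ with $(-1)^{\dim V^K}=a_K$ for those subgroups. Then $a=\deg(-\id_V)$. This is the image under $J$ of the automorphism $-\id$ of the flat bundle $V$ over $BE$.
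\end{proof}

We now define the self-map. The virtual permutation representation of $z$ is zero, so $z$ vanishes in $KO^0(B\Gamma)$. The spectrum of $SO$ is a $ko$-module, and so $z$ acts trivially on it. By (H1), the map $z$ therefore extends to a map
$$
\tilde z\colon G/O\longrightarrow\Map(B\Gamma,SG).
$$
Sending a finite $\Gamma$-set to its set of free orbits defines, by (H2), an additive map $\theta\colon\Map(B\Gamma,QS^0)\to QS^0$ with $\theta(1)=0$. Let $\Psi_0$ be the composite of $1+\theta\tilde z\colon G/O\to SG$ with the projection to $G/O$. Put
$$
\Psi=\Psi_0\cdot(s\circ e)\colon G/O\longrightarrow G/O .
$$

\begin{lemma}\label{lem: marks}
For $a\in[BE,SG]$, the mark of $1+\theta(za)$ at $K$ is
\begin{equation}\label{eq: marks}
1+\frac32\sum_{K_0}\big(a_K^2\,b_{K,K_0}(a)-1\big),
\end{equation}
where $K_0$ runs through the subgroups of index $4$ in $K$.
\end{lemma}

\begin{proof}
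Let $T$ be a finite $\Gamma$-set. If $a$ is an actual $E$-set, then by (H1) $a^T$ is the $(E\times\Gamma)$-set of maps $T\to a$. Its mark at $S\le E\times\Gamma$ is $\prod_{t\in T/S}a_{\mathrm{pr}(S_t)}$, where $\mathrm{pr}$ is the projection to $E$. By continuity this formula holds for all $a$.

For $H\le\Gamma$ put $K_H=\mathrm{pr}(S\cap(E\times H))$. Suppose first that $S$ does not surject onto $\Gamma$. Then $(za)_S=1$, since $z$ restricts to zero on proper subgroups. If $S$ does surject, then
$$
(za)_S=\frac{a_{K_\Gamma}^2\,a_{K_{\{1\}}}}{a_{K_{H_1}}a_{K_{H_2}}a_{K_{H_3}}} .
$$
If moreover $S$ contains $\{1\}\times H_1$, then $K_{H_1}=K_{\{1\}}$ and $K_{H_2}=K_{H_3}=K_\Gamma$, so this mark is again $1$. The same holds for $H_2$ and $H_3$.

Thus $za-1$ has non-zero marks only at graphs of epimorphisms $\rho\colon K\to\Gamma$. At such a graph the mark is $a_K^2\,b_{K,\ker\rho}(a)-1$. In particular $za-1$ is a combination of orbits on which $\Gamma$ acts freely. For a $\Gamma$-free set $N$, the quotient $N/\Gamma$ has
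$$
\frac14\sum_{\rho\in\mathrm{Hom}(K,\Gamma)}|N^{\mathrm{graph}(\rho)}|
$$
points fixed by $K$. Each $K_0$ is the kernel of six epimorphisms, and \eqref{eq: marks} follows.
\end{proof}

\begin{proposition}\label{prop: equivalence}
The map $\Psi$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
We first show that $\Psi$ is bijective on $[BE,G/O]$. Let $M_r$ be the image of this group in the product of the factors $1+8\Z_2$ with $K$ of rank at most $r$. By naturality $\Psi$ acts on each $M_r$. We argue by induction on $r$.

Let $K$ have order two. Then $[BK,G/O]\cong\Z_2$, and $e$ maps it homomorphically onto the infinite group $[BK,BSO_\otimes]$. So $e$ is bijective here, and $s\circ e$ is the identity. The sum in \eqref{eq: marks} is empty. Hence $\Psi$ is the identity on $M_1$.

Let $r\ge2$. Fix the squared marks at the subgroups of rank less than $r$, and let $K$ have rank $r$. The class $e(a)$ is then fixed, because by (H3) it is determined by its restrictions to subgroups of order two. The numbers $b_{K,K_0}(a)$ are fixed as well, because by \eqref{eq: congruence} they are determined by their squares. There is an odd number of subgroups $K_0$, so the sum $B$ of the $b_{K,K_0}(a)$ is odd. By Lemma~\ref{lem: marks}, $\Psi$ acts on the coordinate $y=a_K^2$ by
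$$
y\longmapsto c\,\big(c'+\tfrac32By\big)^2,
$$
where $c$ is a fixed unit, $c'$ is a fixed $2$-adic number, and the expression in parentheses is odd.

For two values $y,y'\in1+8\Z_2$, these expressions differ by $\frac32B(y-y')$, which is divisible by $4$. Their sum is therefore twice a unit. It follows that the map above preserves $2$-adic distances.

So $\Psi$ embeds each fiber of $M_r\to M_{r-1}$ isometrically in another fiber. Both are cosets of the same compact group, with an invariant metric. An isometric self-embedding of a compact metric space is onto. Hence $\Psi$ is bijective on fibers, which completes the induction.

The algebra $H^*(SO;\F_2)$ is generated by suspensions of Stiefel--Whitney classes, and these extend over $SG$. By Leray--Hirsch, $H^*(G/O;\F_2)$ injects into $H^*(SG;\F_2)$. By (H4) it is therefore detected by maps from the spaces $BE$. Every such map factors through $\Psi$ up to homotopy, so $\Psi^*$ is injective. It is then an isomorphism, since the cohomology is finite in each degree. As $G/O$ is simply connected and $2$-complete, $\Psi$ is an equivalence.
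\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: detection}]
Let $\bar\nu\in\pi_d(G/O)$ be the image of $\nu$. The two hypotheses say that $\tilde z_*\bar\nu=0$ and $e_*\bar\nu=0$. So $\Psi_*\bar\nu=0$, and $\bar\nu=0$ by Proposition~\ref{prop: equivalence}.
\end{proof}

\subsection{Proofs of the main results}\label{sec: proofs}

\begin{proof}[Proof of Theorem~\ref{thm: A}]
By Lemmas~\ref{lem: zrel} and~\ref{lem: alpha} and Theorem~\ref{thm: detection}, the class of $\nu$ in $\coker J\subset\pi_{2n}(G/O)$ has odd order. Up to sign, it is the image of $\Sigma_W$ under the Kervaire--Milnor homomorphism $\Theta_{2n}\to\coker J$. This homomorphism is injective because $bP_{2n+1}=0$ \cite{KM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: cont}]
Given a contactomorphism, use it to identify the boundary of the standard ball with $S^{2n-1}$, and apply Theorem~\ref{thm: A}. This proves the first claim. If $\varphi^*\xi_{\st}$ and $\varphi'^*\xi_{\st}$ are isotopic, then $\varphi'\varphi^{-1}$ is isotopic to a contactomorphism by Gray stability. It thus has odd order, and is trivial if it lies in the Sylow $2$-subgroup.

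The class of $d\varphi\oplus1$ in $\pi_{2n-1}SO(2n)$ is the difference between the tangent bundle of the homotopy sphere defined by $\varphi$ and that of $S^{2n}$. Both bundles are stably trivial \cite{KM} and have Euler number $2$. So this class vanishes, and $\varphi^*\xi_{\st}$ is homotopic to $\xi_{\st}$ as an almost contact structure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: B}]
The involution of $W$ and complex conjugation on $B^{2n}$ glue, using invariant collars, to a diffeomorphism of $\Sigma_W$. For odd $n$ it reverses orientation. Hence $2\Sigma_W=0$, and $\Sigma_W=0$ by Theorem~\ref{thm: A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: C}]
We may assume that $\phi$ is supported in the interior of the unit ball. For $\lambda\in[0,1]$ put $\pi_\lambda=(1-\lambda)\id+\lambda\phi$. Choose compatible almost complex structures $J_\lambda$ on $\C^n$ from $i$ to $\phi^*i$, standard outside a compact subset of the open ball.

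We add a trivial factor $\C$, so that the target is $\C^n\times\C$ with $J_\lambda\oplus i$ and $\pi_\lambda\times\id$. Since $\pi_{2n}U(n+1)=0$, there are complex trivializations $\Phi_\lambda$ of its tangent bundle with the following properties. They depend only on the first factor, they are standard outside the ball, and they equal $d\pi_\lambda\oplus1$ for $\lambda=0,1$.

Now run Section~\ref{sec: curves} with $\lambda$ as a further parameter, treated like $x'$, and with the last component of $f$ equal to zero. The last component of a solution satisfies the linear equation and vanishes. The first $n$ components satisfy the equations studied before, so all estimates are unchanged.

In Lemma~\ref{lem: neck} we must keep the almost complex structures split. Take $\psi(y,u)=\Phi_y(\exp_y^{-1}u)$ for a product metric, and let $\chi$ depend only on the first factor. Then interpolate in two steps. The first goes from $\Phi_u$ to $\Phi_y\circ(\tau\oplus1)$, where $\tau$ is a $J_\lambda$-linear parallel transport from $u$ to $y$ in the first factor. This step does not change the almost complex structure. The second goes on to $d\psi+\Phi_y$, and changes the almost complex structure only in the first factor.

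For $\lambda=0,1$ we make all choices linear in the coordinates $\pi_\lambda$, so that (D2) holds there. We obtain Proposition~\ref{prop: local} with $d=2n+1$. The class $\nu$ is now represented by $B^{2n}\times[0,1]$, glued to a standard copy along the boundary by $\phi$ on the top face and by the identity elsewhere. This is $\pm\Sigma_\phi$ with some stable framing. As before, $\nu$ has odd order in $\coker J$. Finally, $\Theta_{2n+1}/bP_{2n+2}$ injects into $\coker J$ \cite{KM}.
\end{proof}

\end{document}
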